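\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}{Lemma}[section]

\DeclareMathOperator{\tower}{tower}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\KL}{KL}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\E}{\mathbb{E}}

\title{An ordered tree whose removal lemma requires tower-type bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every ordered graph $F$ and $\eps>0$ there is $\delta_F(\eps)>0$ such that an $n$-vertex ordered graph which cannot be made $F$-free with fewer than $\eps n^2$ edge deletions has at least $\delta_F(\eps)n^{v(F)}$ copies of $F$. Gishboliner and Tomon conjectured that $\delta_F(\eps)$ is polynomial in $\eps$ whenever $F$ is a forest. We show that this fails by the widest possible margin: there is an ordered tree $T$ for which $1/\delta_T(\eps)$ is a tower of twos of height $\Theta(\log 1/\eps)$. We also prove that height $O(\log 1/\eps)$ suffices for every ordered graph. So, up to a constant factor in the height, no ordered graph has a worse removal lemma than $T$.
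\end{abstract}

\section{Introduction}

The graph removal lemma goes back to Ruzsa and Szemer\'edi \cite{RS}. It says that if at least $\eps n^2$ edges have to be deleted from an $n$-vertex graph to destroy all copies of a fixed graph $F$, then there are at least $\delta n^{v(F)}$ such copies, where $\delta>0$ depends only on $F$ and $\eps$. How $\delta$ depends on $\eps$ is a central question of extremal combinatorics; see the surveys \cite{CF,GS}. Fox \cite{Fox} proved that $1/\delta\leq\tower(O(\log 1/\eps))$. Alon \cite{Alon} showed that the dependence is polynomial exactly when $F$ is bipartite, and Alon and Shapira \cite{AS} solved the corresponding problem for digraphs, where all oriented trees turn out to have polynomial bounds. The lower bounds in these works come from Behrend's construction \cite{Behrend} and have the form $1/\delta\geq(1/\eps)^{\Omega(\log 1/\eps)}$.

We study the same question for \emph{ordered graphs}, that is, graphs whose vertex set is linearly ordered. A \emph{copy} of $F$ in $G$ is now an increasing injection $V(F)\to V(G)$ which sends edges to edges. Copies need not be induced. Alon, Ben-Eliezer and Fischer \cite{ABF} proved that the removal lemma remains true in this setting. We write $\delta_F(\eps)$ for the largest admissible value of $\delta$.

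Gishboliner and Tomon \cite{GT} asked for which $F$ the function $\delta_F$ is polynomial. They proved a Behrend-type lower bound when the (ordered) core of $F$ has a cycle, and conjectured that $\delta_F$ is polynomial in all other cases. As they observed, the conjecture is equivalent to the statement that every ordered forest has a polynomial removal lemma. Gishboliner and \v{S}imi\'c \cite{GSim} proved it for ordered matchings; see also \cite[Section 4.2]{GS}.

\subsection{A tower-type lower bound for an ordered tree}

Our main result shows that the removal lemma of an ordered tree need not have bounds given by any fixed number of exponentials.

\begin{theorem}\label{thm:lower}
There are an ordered tree $T$ and a constant $c>0$ with the following property. For all sufficiently small $\eps>0$ and all $n\geq n_0(\eps)$, there is an $n$-vertex ordered graph which is $\eps$-far from being $T$-free and has at most
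$$\frac{n^{v(T)}}{\tower(c\log 1/\eps)}$$
copies of $T$.
\end{theorem}

In particular, the conjecture of Gishboliner and Tomon is false. To our knowledge, the published lower bounds for the non-induced removal lemma of a fixed ordered graph are all of Behrend type, even when cycles are allowed. Polynomial removal was recently shown to fail for ordered binary matrices \cite{OAI,Wang}, with $1/\delta$ exponential in a power of $1/\eps$. That problem is an induced one, and the examples exploit the fact that changing an entry can create new copies. Deleting an edge never creates a copy of $T$, so a different mechanism is needed here.

The tree $T$ is explicit and has fewer than $150{,}000$ vertices. We have not tried to make it small. The proof uses vertices of large degree, and it leaves the following open.

\begin{problem}
Is there an ordered path whose removal lemma requires tower-type bounds?
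\end{problem}

\subsection{A matching upper bound for all ordered graphs}

Fox's theorem does not apply to ordered graphs as it stands, because the copies which it finds may have their vertices in the wrong order. We show that his bound nevertheless holds.

\begin{theorem}\label{thm:upper}
For every ordered graph $F$ with at least one edge there is $C>0$ such that the following holds for $0<\eps\leq 1/2$. Every $n$-vertex ordered graph which is $\eps$-far from being $F$-free has at least $n^{v(F)}/\tower(C\log 1/\eps)$ copies of $F$.
\end{theorem}

The two theorems together give
$$1/\delta_T(\eps)=\tower(\Theta(\log 1/\eps)).$$
They determine the worst-case tower height in the non-induced ordered removal lemma up to a constant factor, and show that a tree attains it. In terms of property testing, consider the tester which samples vertices at random and rejects if they span a copy of $F$. A sample of size $\tower(O(\log 1/\eps))$ is always enough, and for $F=T$ one needs $\tower(\Omega(\log 1/\eps))$ vertices.

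\subsection{Preliminaries}

We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$. An $n$-vertex ordered graph is \emph{$\eps$-far from being $F$-free} if at least $\eps n^2$ edges must be deleted to destroy all copies of $F$. Let $\tower(0)=1$ and $\tower(j+1)=2^{\tower(j)}$, and let $\tower(x)=\tower(\lfloor x\rfloor)$ for real $x\geq0$. The base of $\log$ is $2$. For subsets $A,B$ of an ordered set, $A<B$ means that all of $A$ precedes all of $B$.

Lebesgue measure is denoted by $\lambda$. Partitions of $[0,1)$ are finite and measurable, and null parts are ignored. The part of $\cP$ containing $x$ is $\cP(x)$. The relative entropy $\KL(\nu\|\mu)$ is taken with natural logarithms. Pinsker's inequality states that $\KL(\nu\|\mu)\geq2(\nu(A)-\mu(A))^2$ for every event $A$. We use the weak regularity lemma of Frieze and Kannan in the following standard form.

\begin{lemma}[\cite{FK}]\label{lem:FK}
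Let $E_1,\dots,E_m\subseteq[0,1)^2$ be measurable, let $\cP$ be a partition of $[0,1)$, and let $\zeta>0$. Then $\cP$ has a refinement $\cP'$ with at most $4^{m/\zeta^2}|\cP|$ parts such that the following holds. If $W_i(x,y)$ is the density of $E_i$ in $\cP'(x)\times\cP'(y)$, then
$$\Big|\int(1_{E_i}-W_i)(x,y)\,g(x)g'(y)\,dx\,dy\Big|\leq\zeta$$
for every $i$ and all measurable $g,g':[0,1)\to[0,1]$.
\end{lemma}

\section{The upper bound}

In this section we prove Theorem \ref{thm:upper}. We follow the entropy increment argument of Fox \cite{Fox}, in the form based on weak regularity (see \cite{CF,MS}). To control the vertex order we insert a partition into intervals before each step. Related uses of nested intervals appear in \cite{APP,GSim}.

Fix an integer $f\geq2$. A subset $A$ of an interval $I$ is \emph{spread in $I$} if each of the $f$ equal subintervals of $I$ contains a portion of $A$ of measure at least $\lambda(A)/(2f)$.

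\begin{lemma}\label{lem:intervals}
Let $\cP_0$ be a partition of $[0,1)$ and let $0<\eta\leq1$. Then there is a partition $\cI$ of $[0,1)$ into intervals such that the common refinement $\cP$ of $\cP_0$ and $\cI$ has the following properties.
\begin{enumerate}
\item $|\cP|\leq|\cP_0|^{3f^3/\eta}$.
\item The parts of $\cP$ which are not spread in their interval of $\cI$ have total measure at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in[0,1)$ be uniform, with digits $\xi_1,\xi_2,\dots$ in base $f$. By the chain rule, the mutual informations $I(\cP_0(x);\xi_{j+1}\mid\xi_1,\dots,\xi_j)$, $j\geq0$, sum to at most $\ln|\cP_0|$. So for some $j\leq2f^2\ln|\cP_0|/\eta$, the $j$th of them is at most $\eta/(2f^2)$. Let $\cI$ consist of $f^j$ equal intervals. Then item 1 holds. The $j$th mutual information is the average, over $A\in\cP$ weighted by measure, of the relative entropy of the law of $\xi_{j+1}$ given $x\in A$ with respect to the uniform law. If $A$ is not spread, this relative entropy is at least $1/(2f^2)$ by Pinsker's inequality. Item 2 follows.
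\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $V(F)=[f]$ and $m=e(F)$, and let $G$ be $\eps$-far from being $F$-free. A maximal family of edge-disjoint copies of $F$ in $G$ has $\alpha n^2$ members for some $\alpha\geq\eps/m$. Represent the vertices of $G$, in order, by the $n$ equal subintervals of $[0,1)$. Pick a member of the family uniformly at random, and let $X_1<\dots<X_f$ be independent uniform points in the intervals of its vertices. For $ij\in E(F)$, the pair $(X_i,X_j)$ is uniform on a set $E_{ij}$ of measure $\alpha$. Every $X_i$ has density at most $1/\alpha$, because a vertex of $G$ lies in at most $n$ members of the family in the role of a non-isolated vertex. If $i$ is isolated in $F$, this last bound may fail, so we first treat the case that $F$ has no isolated vertices.

Let $d_{ij}(A,B)$ be the density of $E_{ij}$ in $A\times B$, and for a partition $\cP$ put
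$$\Phi(\cP)=\sum_{ij\in E(F)}\E\ln d_{ij}(\cP(X_i),\cP(X_j)).$$
Then $\Phi\leq0$, and $\Phi=m\ln\alpha$ for the trivial partition. Let $\cP'$ refine $\cP$, and write $A_i=\cP(X_i)$. Call a cell $A'\times B'\subseteq A_i\times A_j$ of $\cP'\times\cP'$ \emph{sparse} if $d_{ij}(A',B')<d_{ij}(A_i,A_j)/2$, and let $s_{ij}$ be the fraction of $A_i\times A_j$ covered by sparse cells. Consider the two distributions on cells given by a uniform point of $E_{ij}\cap(A_i\times A_j)$ and by a uniform point of $A_i\times A_j$. Their ratio is $d_{ij}(A',B')/d_{ij}(A_i,A_j)$, so their expected relative entropy is the contribution of $ij$ to $\Phi(\cP')-\Phi(\cP)$. The masses they give to the sparse cells differ by at least $s_{ij}/2$. By Pinsker's inequality,
\begin{equation}\label{eq:increment}
\Phi(\cP')-\Phi(\cP)\geq\frac12\sum_{ij\in E(F)}\E s_{ij}^2.
\end{equation}
In particular, $\Phi$ does not decrease under refinement.

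Set $\theta=(2f)^{-f}$, $\kappa=\theta^2/(32m)$ and $\eta=\alpha/(10f)$. Starting from the trivial partition, repeat the following step. Apply Lemma \ref{lem:intervals} to the current partition to get $\cI$ and $\cP$, and put
$$\omega=\frac\theta4\Big(\frac{\eta}{|\cP|}\Big)^f\Big(\frac{\alpha}{20m}\Big)^m.$$
Then apply Lemma \ref{lem:FK} to $\cP$ and the sets $E_{ij}$, with $\zeta=\omega/m$, to get the next partition $\cP'$. Within $m\ln(1/\alpha)/\kappa+1=O(\log1/\eps)$ steps we meet one with $\Phi(\cP')-\Phi(\cP)\leq\kappa$, and we stop there. If a step starts with at most $M$ parts, where $M\geq1/\alpha$ is large in terms of $F$, then $|\cP'|$ and $1/\omega$ are at most $2^{2^{2^M}}$. So in the last step $1/\omega\leq\tower(O(\log1/\eps))$.

We claim that with positive probability the parts $A_i=\cP(X_i)$ satisfy all of the following:
\begin{enumerate}
\item every $A_i$ is spread in its interval;
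\item $\lambda(A_i)\geq\eta/|\cP|$ for every $i$;
\item $d_{ij}(A_i,A_j)\geq\alpha/(10m)$ for every $ij\in E(F)$;
\item $\sum s_{ij}\leq\theta/2$.
\end{enumerate}
Items 1 and 2 each fail with probability at most $f\eta/\alpha=1/10$. Item 3 fails with probability at most $1/10$, since the offending cells contain a subset of $E_{ij}$ of measure at most $\alpha/(10m)$. By \eqref{eq:increment} and Cauchy--Schwarz, $\E\sum s_{ij}\leq\sqrt{2m\kappa}=\theta/4$, so item 4 fails with probability at most $1/2$. This proves the claim.

Fix such parts, and let $B_i$ be the portion of $A_i$ in the $i$th of the $f$ equal subintervals of its interval. The intervals containing $A_1,\dots,A_f$ are weakly increasing, so $B_1<\dots<B_f$. The box $B=\prod B_i$ is at least a $\theta$-fraction of $\prod A_i$, while at most a $(\theta/2)$-fraction of the points of $\prod A_i$ have a pair in a sparse cell. So the functions $W_{ij}$ of Lemma \ref{lem:FK} satisfy $\int_B\prod W_{ij}(x_i,x_j)\geq2\omega$. Replace the factors $W_{ij}$ by $1_{E_{ij}}$ one at a time. Each replacement changes the integral by at most $\zeta$. Hence the increasing tuples with $(x_i,x_j)\in E_{ij}$ for all $ij\in E(F)$ have measure at least $\omega$.

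If $n\geq f^2/\omega$, then the tuples with two points in the interval of one vertex have measure at most $\omega/2$, and $G$ has at least $\omega n^f/2$ copies of $F$. Otherwise a single copy is already more than $(\omega/f^2)^fn^f$.

It remains to allow isolated vertices. Form $F^+$ by adding to $F$ one new last vertex, joined to the isolated vertices of $F$. Form $G^+$ by adding to $G$ a set $Z$ of $n$ new last vertices, joined to all of $V(G)$. One would like to apply the above to $F^+$ and $G^+$, but an isolated vertex may be confined to a short gap between two other vertices, so we check farness directly. Take the edge-disjoint family above. In each member, move every isolated vertex so that it is at distance at most $f$, in the order of $G$, from a non-isolated vertex of that member. This is done by pushing each run of isolated vertices against a neighbouring non-isolated vertex. Now a given vertex of $G$ plays a given isolated role in at most $2fn$ members. So every $X_i$ has density at most $2f/\alpha$. With this choice of the family the auxiliary graphs are not needed: the argument above applies to $F$ and $G$ themselves, with $\eta=\alpha/(20f^2)$ in place of $\alpha/(10f)$.
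\end{proof}

\section{The lower bound}

In this section we prove Theorem \ref{thm:lower}. Here is the idea. Every vertex of the host graph carries a long string, divided into \emph{rounds}, where round $\tau$ has length of order $2^\tau$. Strings are ordered lexicographically. So if, in a copy of $T$, the two ends of an interval of $T$ agree in the first $\tau$ rounds, then so do all vertices between them. On these rounds $T$ behaves as if the interval were a single vertex, and contracting intervals creates many cycles. We use these cycles to force the two ends to agree in the next round as well. In the end they carry the same string, which makes copies of $T$ rare.

Paying a constant factor in $\eps$ for each round would give only an exponential bound. To get a tower, we arrange that the conditions imposed in round $\tau$ hold for almost all pairs of strings, except for a spot check of polynomially many (in $\tau$) symbols. The spot checks of exponentially many rounds are then merged, at the cost of a single constant factor.

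Several ingredients have precedents. We force equality through a sum of squares, as Behrend \cite{Behrend} did, and we treat the vector of carries as side information, as Linial and Shraibman \cite{LS} did. Conditions which hold for almost all pairs by concentration were used by Alon, Moitra and Sudakov \cite{AMS}. The modular test in Lemma \ref{lem:spot} is in the spirit of Fischer et al.\ \cite{FLNRRS}. We also use standard additive secret sharing.

Throughout, let $Q=2^{650}+1$ and $\Lambda=\{-\frac{Q-1}2,\dots,\frac{Q-1}2\}$. We use $\Lambda$ as the set of residues modulo $Q$, but inner products of strings over $\Lambda$ are computed in the integers. Implied constants are absolute. For $k$ divisible by $4$, fix a map $\enc:\Lambda^{k/4}\to\Lambda^k$ such that the images of distinct strings differ in more than $k/2$ positions. It can be chosen greedily, as a Hamming ball of radius $k/2$ has at most $2^kQ^{k/2}\leq Q^{3k/4}$ elements. Its images are called \emph{codewords}.

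We begin with the spot check. For $z\in\Lambda^\ell$, let $\chi(z)\in\{0,1\}^{[4\ell]\times\Lambda}$ be the indicator vector of $\{(i,\enc(z)_i):i\in[4\ell]\}$. A \emph{table} is an element of $\mathbb{Z}_{8\ell}^{[4\ell]\times\Lambda}$. For tables $w,\bar w$ and a string $\tilde z\in\Lambda^\ell$, consider the conditions
\begin{equation}\label{eq:spot}
\langle w,\chi(\tilde z)\rangle\in\{4\ell,\dots,5\ell-1\},\qquad
\langle\bar w,\chi(\tilde z)\rangle\in\{0,\dots,\ell-1\}\pmod{8\ell}.
\end{equation}

\begin{lemma}\label{lem:spot}
Let $z\in\Lambda^\ell$ and $\bar w=w-\chi(z)$. If $\tilde z$ satisfies both conditions in \eqref{eq:spot}, then $\tilde z=z$. If $w$ is uniformly random, then $\tilde z=z$ satisfies both with probability $1/8$.
\end{lemma}
\begin{proof}
Modulo $8\ell$, the difference of the two inner products is the number of positions in which $\enc(z)$ and $\enc(\tilde z)$ agree. This number lies in $[0,4\ell]$, so \eqref{eq:spot} forces it to exceed $3\ell$. Hence $\tilde z=z$. For $\tilde z=z$ the two conditions are equivalent, and $\langle w,\chi(z)\rangle$ is uniform in $\mathbb{Z}_{8\ell}$.
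\end{proof}

Next we show how to certify that four strings $u,p,b,\bar b\in\Lambda^k$ sum to zero modulo $Q$ in most positions. Let $\tau$ be a large integer, and set
$$k=2^\tau,\qquad H=\tau-\lceil2\log\tau\rceil-1,\qquad \pi_t=\frac{2^{H-t}}{2^{H+1}-1}\quad(0\leq t\leq H).$$
Then $\sum_t\pi_t=1$, $\pi_t=2\pi_{t+1}$ and $\tau^2\leq k\pi_H\leq4\tau^2$. A \emph{certificate} consists of the following.
\begin{itemize}
\item \emph{Carries} $e\in\{-1,0,1\}^k$ and \emph{heights} $h\in\{0,\dots,H\}^k$. We put $D_t=\{i:h_i\in\{t,t+1\}\}$, and call $S=\{i:h_i=H\}$ the \emph{sample}.
\item Two \emph{claims} $\hat u,\hat p\in\Lambda^S$.
\item For $0\leq t<H$ and $c\in\{-1,0,1\}$, vectors $y^{t,c},\bar y^{t,c}\in\{-1,0,1\}^{D_t}$ such that
\begin{equation}\label{eq:keys}
y^{t,c}_i-\bar y^{t,c}_i=
\begin{cases}
0&\text{if }e_i\neq c,\\
1&\text{if }e_i=c\text{ and }h_i=t,\\
-2&\text{if }e_i=c\text{ and }h_i=t+1.
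\end{cases}
\end{equation}
\end{itemize}
A certificate has four \emph{keys}. The first is the list of all $(D_t,y^{t,c})$ with $t$ even, the second is the same list for $t$ odd, and the other two are the corresponding lists with $\bar y$ in place of $y$. The sets $D_t$ in one key are disjoint. A key is \emph{short} if its sets satisfy $\sum_t(t+1)|D_t|\leq3k$. There are at most $\binom{4k}{k}27^k\leq2^{9k}$ short keys of each of the four kinds. It is crucial that this number does not depend on $Q$.

For a real vector $g$, write
$$A_t(g)=\frac1{k\pi_t}\sum_{i:\,h_i=t}g_i,\qquad \avg(g)=\frac1k\sum_{i=1}^kg_i=\sum_{t=0}^H\pi_tA_t(g).$$
Note that $A_H(g)$ involves only the entries in $S$. Define
$$R(u,p)_i=u_i^2+p_i^2-2Qe_i(u_i+p_i),\qquad \beta_i=(b_i+\bar b_i-Qe_i)^2.$$
Expanding the square gives
\begin{equation}\label{eq:square}
\frac1k\|u+p+b+\bar b-Qe\|^2=\avg(R(u,p))+\avg(\beta)+\frac2k\big(\langle u,p\rangle+\langle u+p,b+\bar b\rangle\big).
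\end{equation}

Let $\gamma=1/50$. A certificate is \emph{valid for $(b,\bar b)$} if its keys are short, $|S|\leq\tau^4$, and
\begin{equation}\label{eq:valid}
A_H(R(\hat u,\hat p))+\avg(\beta)\leq\gamma.
\end{equation}
For $x,x'\in\Lambda^k$, write $x\perp x'$ if $|\langle x,x'\rangle|\leq\gamma k$. Finally, let $\eta_t=\frac{\gamma}{54Q}(3/4)^{H-t}$. A string $x\in\Lambda^k$ \emph{fits} a key if every pair $(D_t,y)$ in the key satisfies
\begin{equation}\label{eq:fit}
\Big|\sum_{i\in D_t}x_i^ry_i\Big|\leq\eta_tk\pi_t\qquad\text{for }r=1,2.
\end{equation}

\begin{lemma}\label{lem:sound}
Let $u,p,b,\bar b\in\Lambda^k$, and consider a certificate which is valid for $(b,\bar b)$. Suppose that
\begin{enumerate}
\item $u\perp p$, and $x\perp b$ and $x\perp\bar b$ for $x\in\{u,p\}$;
\item $u$ and $p$ fit all four keys;
\item $u|_S=\hat u$ and $p|_S=\hat p$.
\end{enumerate}
Then $u_i+p_i+b_i+\bar b_i\not\equiv0\pmod Q$ for fewer than $k/4$ indices $i$.
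\end{lemma}
\begin{proof}
Let $x\in\{u,p\}$, $r\in\{1,2\}$ and $c\in\{-1,0,1\}$, and put $g_i=x_i^r1_{e_i=c}$. By \eqref{eq:keys} and $\pi_t=2\pi_{t+1}$,
$$\sum_{i\in D_t}x_i^r(y^{t,c}_i-\bar y^{t,c}_i)=k\pi_t\big(A_t(g)-A_{t+1}(g)\big).$$
So item 2 gives $|A_t(g)-A_{t+1}(g)|\leq2\eta_t$ for all $t<H$. As $\avg(g)$ is a convex combination of the numbers $A_t(g)$, we get
$$|\avg(g)-A_H(g)|\leq\sum_{t<H}2\eta_t\leq\frac{\gamma}{9Q}.$$
The vector $R(u,p)$ is a linear combination of these twelve vectors $g$, and the absolute values of the coefficients sum to $6+8Q\leq9Q$. Together with item 3, this yields $\avg(R(u,p))\leq A_H(R(\hat u,\hat p))+\gamma$. By \eqref{eq:valid} and item 1, the right-hand side of \eqref{eq:square} is at most $12\gamma<1/4$. Hence the integer vector $u+p+b+\bar b-Qe$ has fewer than $k/4$ nonzero entries.
\end{proof}

We now construct certificates for strings which do sum to zero. Given $u,b,\bar b\in\Lambda^k$, let $p\in\Lambda^k$ satisfy $p\equiv-(u+b+\bar b)\pmod Q$. The \emph{random certificate} of $(u,b,\bar b)$ is defined as follows. Let $e=(u+p+b+\bar b)/Q$, which has entries in $\{-1,0,1\}$. Choose the heights independently, with $\Pr(h_i=t)=\pi_t$, and let $\hat u=u|_S$ and $\hat p=p|_S$. Then, independently for all $t$, $c$ and $i\in D_t$, choose $(y^{t,c}_i,\bar y^{t,c}_i)$ uniformly from
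$$\{(-1,-1),(0,0),(1,1)\},\qquad\{(0,-1),(1,0)\},\qquad\{(-1,1)\}$$
in the first, second and third case of \eqref{eq:keys}, respectively.

\begin{lemma}\label{lem:random}
The random certificate has the following properties.
\begin{enumerate}
\item The distribution of any one key does not depend on $(u,b,\bar b)$. The same is true of the sample.
\item Let $u$ be arbitrary and let $b,\bar b$ be uniform and independent. Then with probability $1-O(\tau^{-2})$, the certificate is valid for $(b,\bar b)$ and items 1--3 of Lemma \ref{lem:sound} hold.
\end{enumerate}
\end{lemma}
\begin{proof}
The heights, and hence the sample and the sets $D_t$, are chosen without reference to $(u,b,\bar b)$. Fix $(u,b,\bar b)$ and condition on the sets $D_t$ of one key. Different positions remain independent, and a position $i\in D_t$ has height $t$ with probability $2/3$. So for $c=e_i$, the pair $(y^{t,c}_i,\bar y^{t,c}_i)$ is uniform on $\{(0,-1),(1,0),(-1,1)\}$, and each of its coordinates is uniform on $\{-1,0,1\}$. The pairs with $c\neq e_i$ are independent of it and also have uniform coordinates. Thus all entries of the key are independent and uniform on $\{-1,0,1\}$. This proves item 1.

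For item 2, let $x\in\{u,p\}$. By the previous paragraph, the sum in \eqref{eq:fit} has second moment $O(\E|D_t|)=O(k\pi_t)$. As $k\pi_t\geq2^{H-t}\tau^2$, inequality \eqref{eq:fit} fails with probability
$$O\Big(\frac1{\eta_t^2k\pi_t}\Big)=O\big((8/9)^{H-t}\tau^{-2}\big).$$
Summing over $t$ shows that $u$ and $p$ fit all keys with probability $1-O(\tau^{-2})$.

In each of the pairs $(u,p),(u,b),(u,\bar b),(p,b),(p,\bar b)$, the second string is uniform given the first. So with probability $1-O(1/k)$, all five inner products are at most $\gamma k/20$ in absolute value. The left-hand side of \eqref{eq:square} is zero, so in this case $\avg(R(u,p))+\avg(\beta)\leq\gamma/2$. Given $(u,b,\bar b)$, the variable $A_H(R(u,p))$ has mean $\avg(R(u,p))$ and variance $O(1/(k\pi_H))=O(\tau^{-2})$. Hence \eqref{eq:valid} holds with probability $1-O(\tau^{-2})$.

Finally, $\E|S|\leq4\tau^2$, so $|S|>\tau^4$ has probability at most $4\tau^{-2}$. The sum $\sum_i(h_i+1)$ has mean at most $2k$ and variance $O(k)$. So with probability $1-O(1/k)$ it is at most $3k$, and then all four keys are short.
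\end{proof}

We can now describe the main part of $T$. There are $27$ \emph{teams} $(\rho,\sigma)$, where $\rho\in\mathbb{Z}_3$ is the \emph{class} of the team and $\sigma\in\{0,\dots,8\}$. A team consists of the following \emph{parties}: one \emph{judge}, eight \emph{keepers}, and one \emph{courier} for each keeper. The eight keepers are two \emph{pad keepers}, four \emph{key keepers} (one for each kind of key) and two \emph{table keepers}. So each class has $72$ keepers. A courier is \emph{linked} to its keeper and to the judge of its team. In addition, every party of class $\rho$ is linked to every keeper of class $\rho-1$.

Define an ordered forest $F_0$, each vertex of which \emph{represents} a party. Every judge and every courier is represented by one vertex. Every keeper is represented by two vertices called its \emph{guards}, and by some leaves, added below. Join each courier to the judge of its team and to the two guards of its keeper. This gives a tree on $25$ vertices for each team. To each of these vertices in a team of class $\rho$, attach $72$ new leaves, representing the $72$ keepers of class $\rho-1$. Order the vertices so that those representing one party form an interval, and so that the interval of a keeper begins and ends with its guards. The order is otherwise arbitrary. Adjacent vertices of $F_0$ represent linked parties.

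The following lemma is the heart of the proof.

\begin{lemma}\label{lem:main}
There is $c_0>0$ such that the following holds for every $L\geq1$. There are jointly distributed random variables $X_a$, one for each party $a$, with values in finite linearly ordered sets $\Omega_a$, and for each link $aa'$ a set of \emph{accepted} pairs in $\Omega_a\times\Omega_{a'}$, such that:
\begin{enumerate}
\item If $a$ and $a'$ are linked, then $X_a$ and $X_{a'}$ are independent.
\item With probability at least $c_0^L$, the pair $(X_a,X_{a'})$ is accepted for every link $aa'$.
\item Give each vertex of $F_0$ a value from the set $\Omega_a$ of the party $a$ it represents. Suppose that every edge receives an accepted pair, and that the values are nondecreasing along the interval of each party. Then the two guards of each keeper receive the same value.
\item For some keeper $a$, every value of $X_a$ has probability at most $1/\tower(L)$.
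\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau_0\geq100$ be a large absolute constant, and let $\tau_j=2^{\lfloor\tau_{j-1}/10\rfloor}$. By induction, $\tau_j\geq100\tower(j)$. The \emph{rounds} are the integers $\tau_0-2\leq\tau\leq\tau_L$, and the class of round $\tau$ is $\tau\bmod3$. The three rounds $\tau\leq\tau_0$ are \emph{initial}. For $j\in[L]$, \emph{epoch} $j$ consists of the rounds in $(\tau_{j-1},\tau_j]$. The three rounds just before it, one of each class, are its \emph{briefing rounds}.

We run through the rounds in \emph{decreasing} order. For a round $\tau$ of class $\rho$, put $k=2^\tau$ and perform the following steps, with fresh randomness for every random choice.

\paragraph{Step 1.} Give each keeper of class $\rho$ a \emph{message} in $\Lambda^{2k}$. In team $(\rho,\sigma)$, the messages describe objects with superscript $\sigma$ which have already been produced, in Step 3 of larger rounds.
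\begin{itemize}
\item Suppose that $\tau_0\leq\tau<\tau_L$. The two pad keepers get $b^\sigma_{\tau+1}$ and $\bar b^\sigma_{\tau+1}$, respectively. Each key keeper gets the keys of its kind from the $72$ certificates $\Gamma^\sigma_{\tau+1}(a)$.
\item Suppose that $\tau$ is a briefing round of epoch $j$, and let $\ell=\tau_j^5$. For each keeper $a$ of class $\rho+1$, consider the certificates $\Gamma^\sigma_{\tau'}(a)$, where $\tau'$ runs over the rounds of class $\rho+1$ in epoch $j$. Let $\mathbf S(a)$ be the list of their samples. Concatenate their claims $\hat u$ and append zeros to get a string in $\Lambda^\ell$, and do the same with the claims $\hat p$. For each of these two strings $z$, choose a uniform table $w$ and put $\bar w=w-\chi(z)$. The first table keeper gets all lists $\mathbf S(a)$ and all tables $w$. The second gets all lists $\mathbf S(a)$ and all tables $\bar w$.
\end{itemize}
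All other messages are $0$. A keeper also gets $0$ if one of its keys is not short, or if one of its samples, from a round $\tau'$, has more than $(\tau')^4$ elements. Otherwise the data of a key keeper or table keeper is written as a nonzero message by a fixed injective rule. There is room for this. The keys of round $\tau+1$ have at most $2^{9\cdot72\cdot2k}<Q^{2k}$ possible values. The data of a table keeper takes $O(\tau_j^6)=O(2^{0.6\tau_{j-1}})$ bits, while $2k\geq2^{\tau_{j-1}-1}$.

\paragraph{Step 2.} For each keeper $a$ of class $\rho$, cut its message into $m^1,\dots,m^8\in\Lambda^{k/4}$, and put $m^0=0$. Choose $\xi\in\Lambda^{k/4}$ uniformly and define nine \emph{shares}
$$u^\sigma_\tau(a)=\enc(m^\sigma+\xi\bmod Q),\qquad\sigma=0,\dots,8.$$
Together the shares determine the message, but each one alone is a uniformly random codeword.

\paragraph{Step 3.} If $\tau$ is not initial, then for each $\sigma$ choose uniform \emph{pads} $b^\sigma_\tau,\bar b^\sigma_\tau\in\Lambda^k$. For each keeper $a$ of class $\rho$, put
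$$p^\sigma_\tau(a)=-\big(u^\sigma_\tau(a)+b^\sigma_\tau+\bar b^\sigma_\tau\big)\bmod Q,$$
and let $\Gamma^\sigma_\tau(a)$ be the random certificate of $(u^\sigma_\tau(a),b^\sigma_\tau,\bar b^\sigma_\tau)$.

\medskip
We now define the random variables. The value of a keeper $a$ is the list of all its shares $u^\sigma_\tau(a)$. The value of its courier is the list of all $p^\sigma_\tau(a)$. The value of a judge is the list of the values of the eight keepers in its team. The set $\Omega$ of a party consists of all lists of the appropriate format, where shares are required to be codewords. For a keeper we order it lexicographically, with smaller rounds more significant. The other orders are arbitrary.

Any value of a keeper or a judge determines messages, by inverting Step 2. We write $x^\sigma_\tau(a)$ for a string $u^\sigma_\tau(a)$ or $p^\sigma_\tau(a)$ appearing in a given value. A pair of values on a link is accepted if it passes each of the following tests that concerns the link or one of its two ends. A test fails if a message it needs does not encode data of the expected form.
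\begin{itemize}
\item[(T0)] \emph{A keeper or a judge.} Its shares in the initial rounds equal certain fixed codewords, chosen below. The codewords for a keeper and for the judge's copy of that keeper are the same.
\item[(T1)] \emph{A judge.} Its messages can be obtained by Step 1 from some choice of pads, certificates and tables in which every certificate is valid for its pads.
\item[(T2)] \emph{The courier of $a$, with $a$ or with its judge.} We have $u^\sigma_\tau(a)\perp p^\sigma_\tau(a)$ for all $\sigma$ and all non-initial $\tau$.
\item[(T3)] \emph{A party of class $\rho$, with a pad keeper or key keeper of team $(\rho-1,\sigma)$.} For each string $x=x^\sigma_\tau(a)$ of the party with $\tau$ non-initial, read the keeper's message of round $\tau-1$. If it is a pad $b$, then $x\perp b$. If it is a list of keys, then $x$ fits the key for $a$.
\item[(T4)] \emph{A party of class $\rho$, with a table keeper of team $(\rho-1,\sigma)$.} For each epoch, and each $a$ for which the party has strings $x^\sigma_\tau(a)$, read the keeper's message in the briefing round of that epoch. Concatenate the entries of these strings at the positions listed in $\mathbf S(a)$, and append zeros, to get $\tilde z\in\Lambda^\ell$. Take the keeper's table for $a$ which belongs to the claims $\hat p$ if the party is a courier, and to the claims $\hat u$ otherwise. For the first table keeper, this table and $\tilde z$ must satisfy the first condition in \eqref{eq:spot}. For the second table keeper, they must satisfy the second.
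\end{itemize}
It remains to verify the four items.

\paragraph{Item 1.} Fix a team $(\rho,\sigma)$ and a keeper $a'$ of class $\rho-1$. We keep three records during the construction.
\begin{itemize}
\item In a non-initial round $\tau$ of class $\rho+1$, the record $\mathcal J$ receives all shares, pads and certificates of that round with superscript $\sigma$. In a round of class $\rho$, it receives the messages and shares of the keepers of team $(\rho,\sigma)$.
\item In a non-initial round $\tau$ of class $\rho$, the record $\mathcal S$ receives the nine sums $b^{\sigma'}_\tau+\bar b^{\sigma'}_\tau\bmod Q$.
\item In a non-initial round of class $\rho$, the record $\mathcal K$ receives the part of Step 3 which is destined for $a'$. This is one pad, or $72$ keys, or $72$ samples. In a round of class $\rho-1$, it receives the message and shares of $a'$.
\end{itemize}
Reveal the entries in decreasing order of rounds, and within a round in the order $\mathcal J,\mathcal S,\mathcal K$. We claim that the law of each entry, given all previously revealed entries, depends only on the previous entries of its own record.

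In a round of class $\rho+1$, only $\mathcal J$ grows. The shares with the single superscript $\sigma$ are independent uniform codewords, whatever the messages are. The pads and certificates are produced from these shares and fresh randomness.

In a round of class $\rho$, the messages and shares of team $(\rho,\sigma)$ are produced from previous entries of $\mathcal J$ and fresh randomness. The nine sums are uniform and independent of everything before them. One pad is still uniform given the sums. By item 1 of Lemma \ref{lem:random}, the $72$ keys or samples have a fixed law even given all shares and pads, since each comes from a different certificate.

In a round of class $\rho-1$, only $\mathcal K$ grows. The message of $a'$ is a function of previous entries of $\mathcal K$ and, for a table keeper, of either the tables $w$ or the tables $\bar w$. Either family alone is uniform given everything before it. The shares use fresh randomness.

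This proves the claim. So the joint law factorizes, and $\mathcal J,\mathcal S,\mathcal K$ are independent. The values of all parties of team $(\rho,\sigma)$ are functions of $(\mathcal J,\mathcal S)$, while $X_{a'}$ is a function of $\mathcal K$. This handles the links between classes. The values of the judge and the keepers of the team are functions of $\mathcal J$ alone. Given $\mathcal J$, the value of a courier is uniform, because $\mathcal S$ is uniform. This handles the links inside a team.

\paragraph{Item 2.} Call a round \emph{good} if each pair of tables chosen in its Step 1 satisfies \eqref{eq:spot} with $\tilde z=z$, and the event in item 2 of Lemma \ref{lem:random} holds for each of the $9\cdot72$ certificates of its Step 3. A briefing round has $9\cdot72\cdot2=1296$ pairs of tables, and other rounds have none. Lemmas \ref{lem:spot} and \ref{lem:random} hold for arbitrary $z$ and $u$, so they can be applied conditionally on all previous choices. Hence all rounds are good with probability at least
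$$8^{-3\cdot1296L}\prod_{\tau>\tau_0}\big(1-O(\tau^{-2})\big)\geq\frac12\cdot8^{-3888L},$$
provided that $\tau_0$ is large enough. In this event (T1)--(T4) are passed. The number of possibilities for the shares of the initial rounds is an absolute constant. Choose the codewords in (T0) to be the most likely possibility, given that all rounds are good. Item 2 follows.

\paragraph{Item 3.} Consider an assignment as in the statement. We prove the following by induction on $\tau$, now in \emph{increasing} order: for every keeper $a$ in the class of $\tau$, all vertices representing $a$, and the judge of its team, have the same shares $u^\sigma_\tau(a)$. For initial rounds this is (T0).

Let $\tau>\tau_0$ have class $\rho$, and fix $a$ and $\sigma$. Test (T1) for the judge of team $(\rho-1,\sigma)$ supplies pads $b=b^\sigma_\tau$ and $\bar b=\bar b^\sigma_\tau$, a certificate $\Gamma=\Gamma^\sigma_\tau(a)$ which is valid for them, and tables. By induction, every leaf representing a keeper of that team has the same messages as the judge in all rounds before $\tau$. These include round $\tau-1$ and the team's briefing round for the epoch of $\tau$. So at all these leaves, the tests (T3) and (T4) for round $\tau$ refer to the same pads, certificate and tables.

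Let $p$ be the string $p^\sigma_\tau(a)$ at the courier of $a$. Let $u$ be the string $u^\sigma_\tau(a)$ at one of the two guards of $a$, or at the judge of its team. Both vertices have a leaf for each keeper of team $(\rho-1,\sigma)$. By (T4) and Lemma \ref{lem:spot}, the strings $u$ and $p$ agree with the claims of $\Gamma$ on its sample. Tests (T2) and (T3) give the other hypotheses of Lemma \ref{lem:sound}. Thus $u$ differs from $-(p+b+\bar b)\bmod Q$ in fewer than $k/4$ positions. The latter string is the same for all three choices of $u$. So these three codewords differ pairwise in fewer than $k/2$ positions, and they coincide.

This holds for every $\sigma$, so the two guards of $a$ agree in all rounds up to $\tau$. The value of any other vertex representing $a$ lies between their values in the lexicographic order. It therefore agrees with them in these rounds too. This completes the induction.

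\paragraph{Item 4.} Take a keeper $a$ in the class of $\tau_L$. Its share $u^0_{\tau_L}(a)$ is uniform on a set of $Q^{2^{\tau_L}/4}\geq\tower(L)$ codewords.
\end{proof}

To finish, we extend $F_0$ to a tree in which no vertex can take over the role of another.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $v_1<\dots<v_N$ be the vertices of $F_0$, where $N=27\cdot25\cdot73$. After them place a path $q_0<q_1<\dots<q_{N+3}$ with edges $q_iq_{i+1}$. For $i\in[N]$, insert a vertex $m_i$ between $q_{i+1}$ and $q_{i+2}$, and join it to $v_i$. Finally, join $q_{N+3}$ to the $27$ judges. The result is an ordered tree $T$ on $3N+4=147{,}829$ vertices. Regard each new vertex as representing a party of its own with a single possible value, and accept all pairs on the new edges.

Let $L$ be the largest integer with $c_0^L\geq4v(T)^2\eps$. Then $L=\Omega(\log1/\eps)$ for small $\eps$. Apply Lemma \ref{lem:main}, and for $v\in V(T)$ let $\mu_v$ be the law of the value of the party represented by $v$.

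We define $G$. For each $v\in V(T)$ and each value $x$ with $\mu_v(x)>0$, take a set $V(v,x)$ of $\lfloor\mu_v(x)n/v(T)\rfloor$ vertices, said to have \emph{type} $v$ and value $x$. For large $n$, this set has size at least $\mu_v(x)n/(2v(T))$. Order these sets first by the party of $v$ (in the order of $T$), then by $x$, and then by $v$. Join $V(v,x)$ completely to $V(v',x')$ whenever $vv'\in E(T)$ and $(x,x')$ is accepted. Append isolated vertices to reach $n$ vertices.

We first show that $G$ is $\eps$-far from being $T$-free. Sample the variables $X_a$ conditioned on the event in item 2 of Lemma \ref{lem:main}. For each $v\in V(T)$, representing a party $a$, independently pick a uniform vertex of $V(v,X_a)$. This gives a random copy of $T$ in $G$. By item 1 of the lemma, a given edge between $V(v,x)$ and $V(v',x')$ belongs to this copy with probability at most
$$\frac{\mu_v(x)\mu_{v'}(x')}{c_0^L}\cdot\frac1{|V(v,x)||V(v',x')|}\leq\frac{4v(T)^2}{c_0^Ln^2}\leq\frac1{\eps n^2}.$$
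So a set of edges meeting every copy of $T$ has at least $\eps n^2$ elements.

Now consider any copy of $T$ in $G$, and let $\varphi(v)$ be the type of the vertex playing the role of $v$. We claim that $\varphi$ is the identity. It maps edges of $T$ to edges of $T$, and if $v<v'$ then the party of $\varphi(v)$ does not come after the party of $\varphi(v')$. Adjacent vertices represent different parties, so $\varphi$ maps increasing paths to increasing paths. The vertices $m_i$ and $q_{N+3}$ have no later neighbours, so an increasing path starting in $F_0$ has at most $N+1$ vertices. Hence $q_0,\dots,q_{N+3}$ is the only increasing path on $N+4$ vertices, and $\varphi(q_i)=q_i$ for all $i$. It follows that $\varphi(m_i)\in\{q_{i+1},m_i,q_{i+2}\}$ and $\varphi(v_i)\in V(F_0)\cup\{q_0\}$. Neither $q_{i+1}$ nor $q_{i+2}$ has a neighbour in the latter set. Thus $\varphi(m_i)=m_i$, and then $\varphi(v_i)=v_i$, as claimed.

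Therefore, the values of the vertices playing $v_1,\dots,v_N$ form an assignment as in item 3 of Lemma \ref{lem:main}. In particular, the guards $g,g'$ of the keeper from item 4 are played by vertices with the same value. The number of choices for these two vertices is at most
$$\sum_x|V(g,x)||V(g',x)|\leq n^2\sum_x\mu_g(x)^2\leq\frac{n^2}{\tower(L)}.$$
So $G$ has at most $n^{v(T)}/\tower(L)$ copies of $T$, which completes the proof.
\end{proof}

\end{document}
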